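\documentclass[twoside,a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Deciding Hilbert's twenty-first problem\\ for systems over $\Qb(x)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm which decides whether a linear differential system
over $\Qb(x)$, of any dimension, is equivalent to a Fuchsian system with
poles in a prescribed set, and finds such a system if there is one.
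It rests on a bound valid for arbitrary complex monodromy: if an
$n$-dimensional representation comes from a Fuchsian system with $m$ poles,
then it comes from one whose exponents have real parts at most doubly
exponential in a polynomial of $n$ and $m$. Exponentially large exponents
can be unavoidable already for five poles. The proof follows the finite
dimensional intersection of a maximal $\C[x]$-order and a maximal order at
infinity along a sequence of Schlesinger transformations.
\end{abstract}

\bigskip
\noindent
\textbf{Mathematics Subject Classification:} 34M50, 34M03, 68W30

\section{Introduction}

A linear differential system is called {\em Fuchsian}, with poles in
$S=\{a_1,\ldots,a_m\}\subset\C$, if it has the form
\begin{equation}\label{eq:fuchs}
y'=\Bigl(\sum_{i=1}^m\frac{A_i}{x-a_i}\Bigr)y,\qquad
A_i\in M_n(\C),\qquad \sum_{i=1}^mA_i=0.
\end{equation}
The eigenvalues of $A_i$ are its {\em exponents} at $a_i$. Hilbert's
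twenty-first problem asks whether every representation of the fundamental
group of $\mathbb P^1\setminus S$ is the monodromy of such a system.
Bolibrukh~\cite{Bol90} showed that this is not the case. There remains the
problem of telling the {\em realizable} representations from the others,
and this is our subject.

\medskip
Two systems $y'=Ay$ and $y'=\tilde Ay$ with rational coefficients are
{\em equivalent} if $\tilde A=T^{-1}AT-T^{-1}T'$ for some
$T\in GL_n(\C(x))$. Every representation is the monodromy of a system with
regular singularities, and this system is unique up to equivalence
(see~\cite{AB}). So the problem is to recognize the systems which are
equivalent to one of the form~(\ref{eq:fuchs}). For the algorithm we assume
that a representation is given by such a system, with algebraic numbers as
coefficients.

A representation is realizable if it is irreducible (Bolibrukh,
see~\cite{AB}, and Kostov~\cite{Kostov}), if one of the local monodromies
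is diagonalizable, or if $n\leq2$ (see~\cite{AB}). Complete answers are
known for $n=3$ \cite{AB,Bol90} and $n=4$ \cite{Glad}; the general problem
is recorded as open in~\cite{BMM}. In arbitrary dimension, the existence of
a stable logarithmic connection with the given monodromy is
sufficient~\cite{Bol01}, and the existence of a semistable one is
necessary. V'yugin~\cite{Vyugin} made these two conditions algorithmic, but
they do not cover the cases in between. Corel and Compoint~\cite{CC} gave
procedures for following the underlying bundle through local modifications.
The question also arises in the computation of Feynman integrals. There the
reduction method of Lee~\cite{Lee} leaves certain degenerate cases
undecided, and Lee and Pomeransky~\cite{LP} give a criterion for reduction
with prescribed non-resonant exponents. The difficulty in general is that
the monodromy fixes the exponents only modulo integers, so that infinitely
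many choices have to be excluded. We know of no earlier decision procedure
for $n\geq5$.

We describe lattices and their endomorphisms in the same terms as Ivanyos, Kutas and R\'onyai~\cite{IKR}. In order to split
a matrix algebra over $\mathbb F_q(x)$, they intersect a maximal order over
the polynomial ring with a maximal order over the valuation ring at
infinity. The result is a finite dimensional algebra $C$, which can be read
off from a reduced basis. In our setting a logarithmic lattice yields a
Fuchsian system exactly when its algebra $C$ is a full matrix algebra. We
move from lattice to lattice by elementary steps. The main observation is
that the transcendence degree of the coefficients of the system,
{\em minus the dimension of $C$}, can be kept from decreasing along these
steps. This allows us to bound the number of steps by a counting argument
of the kind used by Novikov and Yakovenko~\cite{NY} for chains of
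polynomial ideals.

Section~\ref{sec:lattices} collects the facts on reduced bases and on $C$.
In Section~\ref{sec:log} we describe logarithmic lattices, the steps
between them, and coordinates for both. Section~\ref{sec:find} contains the
bound on the number of steps, an example with large exponents, and the
algorithm. The outcome is the following.

\begin{theorem}\label{thm:alg}
There is an algorithm which, given $A\in M_n(\Qb(x))$ and a finite set
$S\subset\Qb$, decides whether $y'=Ay$ is equivalent to a Fuchsian system
with poles in $S$. If it is, the algorithm returns a transformation
$T\in GL_n(\Qb(x))$ to such a system.
\end{theorem}

\begin{theorem}\label{thm:bound}
Let $B(n,m)$ be the least number such that, for every set $S$ of $m$
points, every realizable $n$-dimensional complex representation is the
monodromy of a system~(\ref{eq:fuchs}) all of whose exponents $\beta$
satisfy $|\re\beta|\leq B(n,m)$. Then
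$$B(n,m)\leq 2^{2^{O(mn^4\log(mn))}},\qquad\mbox{and}\qquad
B(6r,5)\geq 2^{r-5}\quad(r\geq3).$$
\end{theorem}

The implied constants in this paper are absolute and effective. The
assumption $\infty\notin S$ is harmless, since a M\"obius transformation
achieves it. We assume $n,m\geq2$, the other cases being trivial.

Theorem~\ref{thm:bound} reduces the problem, for every complex
representation, to an explicit finite list of exponents. The passage from
monodromy matrices to a system is transcendental, and we do not claim an
algorithm with the matrices as input. We have not tried to make the
algorithm practical, and the gap between the two bounds on $B(n,m)$ remains
open.

\section{Lattices and their finite algebras}
\label{sec:lattices}

Let $R$ be the ring of rational functions of degree at most $0$, and let
$V$ be a vector space of dimension $n$ over $\C(x)$. A {\em lattice} over
$\C[x]$ or over $R$ is the module spanned by a basis of $V$. We fix an
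$R$-lattice $M$ and consider $\C[x]$-lattices $L$.

The next statement is a form of the Birkhoff--Grothendieck theorem. It is
obtained by running the basis reduction of Lenstra~\cite{Lenstra}, which
uses only field operations, in the coordinates given by a basis of $M$
(see also~\cite[Section~2]{IKR}).

\begin{proposition}\label{prop:reduced}
There are a basis $b_1,\ldots,b_n$ of $L$ and integers
$d_1\geq\ldots\geq d_n$ such that $x^{d_1}b_1,\ldots,x^{d_n}b_n$ is a basis
of $M$. If $V=\C(x)^n$ and both lattices have bases in $k(x)^n$ for a
subfield $k$ of $\C$, then the $b_j$ can be chosen in $k(x)^n$. For
$k=\Qb$ they can be computed.
\end{proposition}

We call such a basis {\em reduced}. For every integer $h$ we have
\begin{equation}\label{eq:sections}
L\cap x^{-h}M=\Bigl\{\sum_j f_jb_j:\ f_j\in\C[x],\ \deg f_j\leq d_j-h\Bigr\}.
\end{equation}
Hence $d=(d_1,\ldots,d_n)$ is independent of the basis, and the
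space~(\ref{eq:sections}) is zero if and only if $d_1<h$.

\begin{definition}
The vector $d$ is the {\em type} of $L$, and $\deg L=\sum_jd_j$. For a
subspace $W$ of $V$, we write $\deg(L\cap W)$ for the degree of $L\cap W$
with respect to $M\cap W$.
\end{definition}

The rings $\Lambda=\mathrm{End}_{\C[x]}(L)$ and $\Delta=\mathrm{End}_R(M)$
are maximal orders in $\mathrm{End}(V)$. As in~\cite{IKR}, we put
$C=\Lambda\cap\Delta$.

\begin{lemma}\label{lem:C}
Let $b$ be a reduced basis of $L$, of type $d$.
\begin{enumerate}
\item[(i)] In the basis $b$, the algebra $C$ consists of the polynomial
matrices $u$ with $\deg u_{jl}\leq d_j-d_l$. Its dimension is
$c(d)=\sum_{j,l}\max(0,d_j-d_l+1)$. We have $C\cong M_n(\C)$ if and only if
all the $d_j$ are equal.
\item[(ii)] The reduced bases of $L$ are the bases $bu$ with
$u\in C^\times$, and $C^\times$ is a nonempty Zariski open subset of $C$.
\item[(iii)] If $d=0$, then $\deg(L\cap W)\leq0$ for every subspace $W$.
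\end{enumerate}
\end{lemma}

\begin{proof}
A matrix $u$ preserves $L$ when its entries are polynomials, and it
preserves $M$ when $x^{d_l-d_j}u_{jl}\in R$ for all $j,l$. This describes
$C$. If the $d_j$ are equal, then $C=M_n(\C)$. Otherwise
$C\cap x^{-1}\Delta$ is a nonzero ideal of strictly upper triangular
matrices. For (ii), note that $bu$ is reduced exactly when $uL=L$ and
$uM=M$, and that the units of a finite dimensional algebra form an open
set. If $d=0$, then $L\cap x^{-1}M=0$. So no entry of the type of
$L\cap W$ is positive, which gives (iii).
\end{proof}

\section{Logarithmic lattices}
\label{sec:log}

\subsection{Preliminaries}

To a system $y'=Ay$ we attach the space $V=\C(x)^n$ with the connection
$\nabla v=v'-Av$. Equivalent systems correspond to different bases of $V$.
Put $q=\prod_i(x-a_i)$. A $\C[x]$-lattice $L$ is {\em logarithmic} if
$q\nabla L\subseteq L$. From now on $M$ is an $R$-lattice with
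$x^2\nabla M\subseteq M$. In other words, $M$ is a lattice in which
$\infty$ is an ordinary point. There is at most one such lattice, because
its completion is spanned by the formal solutions at $\infty$.

In a reduced basis of a logarithmic lattice the system has the matrix
$P/q$, where $P$ is a polynomial matrix. The condition on $M$ says that
\begin{equation}\label{eq:degP}
\deg P_{jl}\leq m-2+d_j-d_l\quad(j\neq l),\qquad
\deg(P_{jj}-d_jx^{m-1})\leq m-2.
\end{equation}
Thus {\em the system is equivalent to one of the form~(\ref{eq:fuchs}) if
and only if $M$ exists and there is a logarithmic lattice of type $0$.}
The {\em exponents} of $L$ at $a_i$ are the eigenvalues of the residue
$A_i=P(a_i)/q'(a_i)$. By~(\ref{eq:degP}) and the residue theorem for the
trace of $P/q$, the degree of $L$ is the sum of all its exponents. This is
the {\em Fuchs relation}. It applies equally to $L\cap W$ for a
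$\nabla$-stable subspace $W$.

We need some local facts. Put $t=x-a_i$, $\OO=\C[[t]]$ and $K=\C((t))$, and
denote completions at $a_i$ by a hat. A lattice $\hat L$ is logarithmic if
it is stable under $\Theta=-t\nabla$. The map induced by $\Theta$ on
$\hat L/t\hat L$ is the residue, and $\Theta(t^{-w}v)=t^{-w}(\Theta+w)v$.
Given one logarithmic $\C[x]$-lattice, the others are obtained by replacing
its completions at the points of $S$ by arbitrary logarithmic
$\OO$-lattices.

A basis $e_1,\ldots,e_n$ of $\hat V$ is {\em constant} if its $\C$-span $E$
is stable under $\Theta$ and no two eigenvalues of $\Theta|_E$ differ by a
nonzero integer. The following is classical; part (i) is Levelt's normal
form (see~\cite{AB}).

\begin{proposition}\label{prop:levelt}
Let $\hat L$ be a logarithmic lattice.
\begin{enumerate}
\item[(i)] There are a constant basis $e_1,\ldots,e_n$ and integers
$w_1\geq\ldots\geq w_n$ such that $\hat L=\bigoplus_j t^{-w_j}\OO e_j$, and
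$\Theta|_E$ is upper triangular with eigenvalues in the strip
$0\leq\re\beta<1$. The lattice $\bigoplus_j\OO e_j$ is the only logarithmic
lattice with exponents in this strip.
\item[(ii)] If no two exponents of $\hat L$ differ by a nonzero integer,
then $\hat L$ has a constant basis.
\end{enumerate}
\end{proposition}

The logarithmic $\C[x]$-lattice with all exponents in the strip is the
{\em canonical lattice} $L^0$.

\begin{lemma}\label{lem:graded}
Let $E$ be the span of a constant basis. Let $X$ be a $\Theta$-stable
$\OO$-lattice or a $\Theta$-stable $K$-subspace in $\hat V$. If
$\sum_\nu t^\nu v_\nu\in X$ with $v_\nu\in E$, then $t^\nu v_\nu\in X$ for
every $\nu$. In particular, a stable subspace is spanned by a
$\Theta$-invariant subspace of $E$.
\end{lemma}

\begin{proof}
The spectra of $\Theta$ on the spaces $t^\nu E$ are pairwise disjoint.
Hence a suitable polynomial in $\Theta$ maps the given element to
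$t^\nu v_\nu$, up to an error divisible by any prescribed power of $t$. As
$X$ is closed in the $t$-adic topology, it contains $t^\nu v_\nu$.
\end{proof}

A sequence $\beta_1,\ldots,\beta_n$ is {\em admissible} if
$\beta_l-\beta_j$ is not a positive integer for any $j<l$. Equivalently,
the numbers
$$\pi_\nu=\prod_{j<l}(\beta_l-\beta_j-\nu)\qquad(\nu\geq1)$$
are all nonzero. The next lemma is well known, but we need a degree
estimate from its proof.

\begin{lemma}\label{lem:flag}
Let $\Theta v=Uv-tv'$ on $K^n$, where $U=\sum_{\nu\geq0}U_\nu t^\nu$ and
$U_0$ is upper triangular with admissible diagonal. There is exactly one
$\Theta$-stable full flag in $K^n$ which induces the standard flag on
$\OO^n/t\OO^n$. It is spanned by the columns of a matrix
$F=I+\sum_{\nu\geq1}F_\nu t^\nu$ with strictly lower triangular $F_\nu$.
The entries of $F_\nu$ are integer polynomials of degree at most
$(2\nu-1)(n^2+1)$ in the entries of $U_0,\ldots,U_\nu$ and in
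$1/\pi_1,\ldots,1/\pi_\nu$.
\end{lemma}

\begin{proof}
By Gaussian elimination, a flag inducing the standard flag is spanned by a
unique matrix $F$ of the stated shape. The flag is stable if and only if
$UF-tF'=FG$ with an upper triangular $G=\sum_{\nu\geq0}G_\nu t^\nu$. This
means that $G_0=U_0$ and, for $\nu\geq1$,
$$[U_0,F_\nu]-\nu F_\nu-G_\nu=
-U_\nu-\sum_{0<\mu<\nu}(U_\mu F_{\nu-\mu}-F_\mu G_{\nu-\mu}).$$
The strictly lower triangular part of this equation is a linear system for
$F_\nu$. If the positions are ordered by their distance from the diagonal,
its matrix is triangular, with determinant $\pi_\nu$. So $F_\nu$ is
uniquely determined, and the remaining part of the equation gives $G_\nu$.
By Cramer's rule, the degrees of $F_\nu$ and $G_\nu$ exceed that of the
right-hand side by at most $n(n-1)/2+1$. The bound follows by induction on
$\nu$, for $F_\nu$ and $G_\nu$ together.
\end{proof}

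\subsection{States and steps}

We describe lattices by flags and integer weights, as
in~\cite{AB,CC}. Suppose that a $\Theta$-stable full flag is given in the
completion of $V$ at $a_i$. Choose a basis $f_{i1},\ldots,f_{in}$ of
$\hat L$ whose initial segments span the members of the flag. In this basis
$\Theta$ is upper triangular, so the flag puts the exponents in an order
$\beta_{i1},\ldots,\beta_{in}$.

\begin{definition}
A {\em state} consists of $(V,\nabla,M)$, a logarithmic lattice $L$ with
$0\leq\deg L<n$, and a $\Theta$-stable full flag at each $a_i$, such that
each sequence $\beta_{i1},\ldots,\beta_{in}$ is admissible. Put $H=2mn$.
The state is {\em bounded} if its type satisfies $d_1\leq H$.
\end{definition}

Let $w=(w_{ij})$ be integers with $w_{i1}\geq\ldots\geq w_{in}$ for all
$i$. Let $L_w$ be the lattice with completion
$\bigoplus_j t^{-w_{ij}}\OO f_{ij}$ at $a_i$, which agrees with $L$ outside
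$S$. Because the weights are non-increasing, $L_w$ is logarithmic and
independent of the choice of the $f_{ij}$. With respect to the same flags
its exponents are $\beta_{ij}+w_{ij}$, and these are again admissible. We
have $\deg L_w=\deg L+\sum w_{ij}$ and $(L_w)_{w'}=L_{w+w'}$.

Now let $s$ be a state, and let $\gamma=(\gamma_{ij})$, with
$1\leq i\leq m$ and $1\leq j<n$, be a vector of nonnegative integers with
sum $|\gamma|$. There is a unique $w$ such that
$$w_{ij}-w_{i,j+1}=\gamma_{ij},\qquad w_{in}=0\ \ (i\geq2),\qquad
0\leq\deg L_w<n.$$
It depends only on $\gamma$ and $\deg L$, and it satisfies
$|w_{ij}|\leq|\gamma|$. We write $s[\gamma]$ for the state with lattice
$L_w$ and the same flags. Then $s[\gamma][\gamma']=s[\gamma+\gamma']$. A
{\em step} is a passage from $s$ to $s[\gamma]$ with $|\gamma|=1$; it is an
elementary Schlesinger transformation.

\begin{definition}
For a bounded state $s$, let $\ell(s)$ be the least number of steps leading
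from $s$ to a state of type $0$ through bounded states only. If there is no
such path, put $\ell(s)=\infty$.
\end{definition}

We show that nothing is lost by using only bounded states. The last
paragraph of the proof is the usual estimate for the type of a connection,
see for example~\cite[Proposition~1]{GV}.

\begin{proposition}\label{prop:path}
Suppose that $(V,\nabla,M)$ has a logarithmic lattice of type $0$. Then
there is a bounded state $s_0$ with $\ell(s_0)<\infty$ whose lattice is
$(x-a_1)^cL^0$, where $c=\lfloor\deg L^0/n\rfloor$. Moreover $0\leq c<m$.
\end{proposition}

\begin{proof}
Let $L^*$ have type $0$. Apply Proposition~\ref{prop:levelt}(i) to $L^*$ at
each $a_i$, and take the flags spanned by the constant bases
$e_{i1},\ldots,e_{in}$. The exponents $\beta^0_{ij}$ of $L^0$ lie in the
strip, so they are admissible, and $0\leq\deg L^0<mn$. Hence these flags
and the lattice $(x-a_1)^cL^0$ form a state $s_0$. Also $L^*=L^0_{w^*}$ for
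some $w^*$. Let $\gamma^*$ be the vector of consecutive differences of
$w^*$. The lattice of $s_0[\gamma^*]$ is $L^*$ multiplied by a rational
function. So the entries of its type are equal, and they are $0$ because
the degree lies in $[0,n)$.

Let $W\neq0$ be a $\nabla$-stable subspace of $V$. By
Lemma~\ref{lem:graded} its completion at $a_i$ has a basis of vectors
$$v_j\in e_{ij}+\sum_{l<j}\C e_{il}\qquad(j\in J_i),$$
for some set $J_i$ of $\dim W$ indices. For non-increasing weights $w$, the
vectors $t^{-w_{ij}}v_j$ lie in $\hat L^0_w$ and are independent modulo
$t\hat L^0_w$. Hence they form a basis of $\hat L^0_w\cap\hat W$, and
$\Theta$ is triangular in this basis. The Fuchs relation gives
$$\deg(L^0_w\cap W)=\sum_i\sum_{j\in J_i}(\re\beta^0_{ij}+w_{ij}).$$
Consequently
$$\varphi_W(\gamma)=\frac{\deg(L^0_w\cap W)}{\dim W}-\frac{\deg L^0_w}{n}$$
is an affine function of the differences $\gamma$ of $w$. The coefficient
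of $\gamma_{ij}$ is $|J_i\cap[1,j]|/\dim W-j/n$, which lies in $[-1,1]$. We
have $\varphi_W(0)<m$, and $\varphi_W(\gamma^*)\leq0$ by
Lemma~\ref{lem:C}(iii). Therefore $\varphi_W(\tau\gamma^*)<m$ for all real
$\tau\in[0,1]$.

Follow the vector $\lfloor\tau\gamma^*\rfloor$ as $\tau$ grows from $0$ to
$1$. When several coordinates jump together, raise them one at a time. This
is a path of steps from $0$ to $\gamma^*$, and each of its vertices
$\gamma$ differs from some $\tau\gamma^*$ by at most $1$ in every
coordinate. Hence $\varphi_W(\gamma)\leq m+m(n-1)=mn$ for every $W$.

Let $b$ be a reduced basis for $s_0[\gamma]$, of type $d$. Let $j$ be the
first index with $d_j-d_{j+1}>m-2$, or $j=n$ if there is none.
By~(\ref{eq:degP}), the span $W$ of $b_1,\ldots,b_j$ is $\nabla$-stable.
The degree of the state is less than $n$, so
$d_j\leq(d_1+\ldots+d_j)/j<\varphi_W(\gamma)+1$, and $d_j\leq mn$. It
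follows that $d_1\leq mn+(n-1)(m-2)\leq H$. Thus all states on the path are
bounded.
\end{proof}

\subsection{Coordinates}

Let $k$ be the algebraic closure of $\Q(a_1,\ldots,a_m)$ in $\C$.
Transcendence degrees are taken over $k$.

A {\em frame} of a bounded state consists of a reduced basis $b$ and
matrices $g_1,\ldots,g_m\in GL_n(\C)$ such that the columns of $g_i$, read
in the basis $b$, span the flag induced on $L/(x-a_i)L$. By
Lemma~\ref{lem:C}, the frames of the state are obtained from one of them by
\begin{equation}\label{eq:frames}
b\mapsto bu,\qquad g_i\mapsto u(a_i)^{-1}g_iz_i,
\end{equation}
where $u\in C^\times$ and the $z_i$ are invertible upper triangular
matrices. The substitution has $c(d)+e$ free parameters, where
$e=mn(n+1)/2$.

The {\em point} of a frame is the list $p$ of the coefficients of $P$ and
the entries of the matrices $g_i$ and $\bar g_i=g_i^{-1}$. A bounded type
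has $-(n-1)H\leq d_j\leq H$. So there are at most $(nH+1)^n$ bounded types,
and the entries of $P$ have degree less than $m+nH$. With
$$D=3mn^4$$
we may therefore regard $p$ as an element of $\C^D$, padding with zeros if
necessary. We also have $c(d)\leq n^2(nH+1)\leq D$.

The points of states of type $d$ satisfy the following {\em structure
equations}: the linear conditions~(\ref{eq:degP}), the vanishing of the
padding, $g_i\bar g_i=I$, and the condition that $\bar g_iA_ig_i$ is upper
triangular. These are defined over $k$ and have degree at most $3$. The
diagonal entries $\beta_{ij}$ of $\bar g_iA_ig_i$ are polynomials in $p$,
and so are the products $\pi_{i,\nu}$ formed from them. Call $p\in\C^D$
{\em admissible} if no $\pi_{i,\nu}$ vanishes at $p$. By
Lemma~\ref{lem:flag}, an admissible solution of the structure equations is
a point of a state of type $d$, which is unique up to isomorphism. We write
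$\ell(p)$ for the value of $\ell$ at this state. A point is always
considered together with its type.

\begin{lemma}\label{lem:poly}
Let $d$ be a bounded type and $N\geq0$.
\begin{enumerate}
\item[(i)] For $|\gamma|\leq N$ and $h\in\{1,H+1\}$ there is a finite set
of polynomials over $k$, of degree $(mn(N+1))^{O(1)}$, with the following
property. If $p$ is a point of a state $s$ of type $d$, then the largest
entry of the type of $s[\gamma]$ is less than $h$ if and only if one of the
polynomials is nonzero at $p$. For $k=\Qb$ they can be computed.
\item[(ii)] There is a set $Z_{d,N}\subseteq\C^D$, defined by polynomials
over $k$ of degree $(mn(N+1))^{O(1)}$, such that an admissible $p$ lies in
$Z_{d,N}$ if and only if it is a point of a state of type $d$ and
$\ell(p)>N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_w$ be the lattice of $s[\gamma]$; here $w$ depends only on $d$ and
$\gamma$, and $|w_{ij}|\leq N$. By~(\ref{eq:sections}) we have to express
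that $L_w\cap x^{-h}M=0$. In the reduced basis of $s$, the elements of this
space are the vectors $v=f/q^N$ which satisfy two conditions. First, $f$ is
a polynomial vector with $\deg f_j\leq d_j-h+mN$. Second, for all $i$ and
$j$, the $j$th coordinate of $F^{-1}\bar g_iv$ has order at least $-w_{ij}$
at $a_i$. Here $F$ is the matrix of Lemma~\ref{lem:flag} for
$U=\bar g_i(tP/q)g_i$.

This is a homogeneous linear system for the at most $n(H+mN+1)$
coefficients of $f$. It involves the expansion of
$F^{-1}=\sum_{\mu<n}(I-F)^\mu$ up to order $2N$. The Taylor coefficients of
$U$ are polynomials in $p$ over $k$ of degree at most $3$. So by
Lemma~\ref{lem:flag} the entries of the system are polynomials of degree
$(n(N+1))^{O(1)}$ in $p$ and the $1/\pi_{i,\nu}$ with $\nu\leq2N$. The
system has only the zero solution if and only if one of the minors of size
equal to the number of unknowns is nonzero. We clear the denominators of
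these minors by a power of $\prod_i\prod_{\nu\leq2N}\pi_{i,\nu}$, which
does not vanish at admissible points. This proves (i).

The case $h=H+1$ of (i) tests whether $s[\gamma]$ is bounded. The case
$h=1$ tests whether it has type $0$, since its degree is nonnegative. For
each path of at most $N$ steps starting at $\gamma=0$, form all products
with one factor for each vertex: a polynomial from (i) with $h=1$ for the
last vertex, and one with $h=H+1$ for each of the others. Then
$\ell(p)\leq N$ if and only if one of these products, for one of these
paths, is nonzero at $p$. Let $Z_{d,N}$ be defined by all the products
together with the structure equations.
\end{proof}

A step may change the type, and with it the number of free parameters in a
reduced basis. The dimension of $C$ accounts for exactly this change. For a
point $p$ of a state of type $d$ we put
$$\delta(p)=\td k(p)-c(d).$$
This is an integer in $[-D,D]$.

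\begin{lemma}\label{lem:delta}
Let $s$ and $s'$ be bounded states, with $s'$ obtained from $s$ by one
step. For every point $p$ of $s$ there is a point $p'$ of $s'$ with
$\delta(p')\geq\delta(p)$.
\end{lemma}

\begin{proof}
Let $L,L'$ be the lattices and $d,d'$ the types of the two states. Suppose
that the step has $\gamma_{ij}=1$, and put $t=x-a_i$. Then $L'$ is a power
of $x-a_1$ times the lattice $L^+$ whose completion at $a_i$ has the basis
\begin{equation}\label{eq:step}
t^{-1}f_{i1},\ldots,t^{-1}f_{ij},\ f_{i,j+1},\ldots,f_{in},
\end{equation}
and which agrees with $L$ elsewhere.

Identify $V$ with $\C(x)^n$ by the frame of $p$, and let $k_1$ be the
algebraic closure of $k(p)$ in $\C$. By Lemma~\ref{lem:flag} the flags have
bases with coefficients in $k_1$. The lattice $L^+$ is generated by $L$ and
the first $j$ columns of $t^{-1}g_i$, so $L'$ has a basis over $k_1(x)$. By
Proposition~\ref{prop:reduced}, $s'$ has a frame defined over $k_1$. Apply
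to this frame a substitution~(\ref{eq:frames}) whose parameters are
algebraically independent over $k_1$. This is possible because $\C$ has
infinite transcendence degree over $k_1$. Let $p'$ be the point of the new
frame, and let $T\in GL_n(\C(x))$ be the matrix of its reduced basis. Let
$\mathcal K$ be the field generated over $k$ by $p$, $p'$ and the
coefficients of the entries of $T$, written in lowest terms with monic
denominators. The parameters can be recovered over $k_1$ from $T$ and $p'$.
Hence
\begin{equation}\label{eq:lower}
\td\mathcal K\geq\td k(p)+c(d')+e.
\end{equation}

Next identify $V$ with $\C(x)^n$ by the frame of $p'$, and let $k_2$ be the
algebraic closure of $k(p')$ in $\C$. In these coordinates $L'$, $L^+$, $M$
and, by Lemma~\ref{lem:flag}, the flags are defined over $k_2$. We claim
that $L$ is defined over $k_2$ as well. We have
$tL^+\subseteq L\subseteq L^+$. The subspace $L/tL^+$ of $L^+/tL^+$ is
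invariant under the residue. It is complementary to the invariant subspace
spanned by the first $j$ vectors in~(\ref{eq:step}). The eigenvalues on the
latter are $\beta_{i1}+1,\ldots,\beta_{ij}+1$, so those on $L/tL^+$ are
$\beta_{i,j+1},\ldots,\beta_{in}$. By admissibility the two lists are
disjoint. Thus $L/tL^+$ is a sum of generalized eigenspaces of a matrix
over $k_2$, which proves the claim.

It follows that $s$ has a frame defined over $k_2$. The frame of $p$, whose
reduced basis now has the matrix $T^{-1}$, is obtained from it by some
substitution~(\ref{eq:frames}). So $\mathcal K$ lies in the field generated
over $k_2$ by the parameters of that substitution, and
\begin{equation}\label{eq:upper}
\td\mathcal K\leq\td k(p')+c(d)+e.
\end{equation}
Comparing (\ref{eq:lower}) with (\ref{eq:upper}) gives
$\delta(p')\geq\delta(p)$.
\end{proof}

\section{Finding a lattice of type $0$}
\label{sec:find}

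The following theorem is the structural result behind the algorithm. In its
proof we use the B\'ezout inequality (see~\cite{Heintz}): a subset of
$\C^D$ defined by any number of polynomials of degree at most $G$ has at
most $(G+1)^D$ irreducible components.

\begin{theorem}\label{thm:struct}
There is an effective bound $N^*=N^*(n,m)=2^{2^{O(D\log D)}}$ such that
every bounded state $s$ with $\ell(s)<\infty$ has $\ell(s)\leq N^*$.
\end{theorem}

\begin{proof}
If $0<\ell(s)<\infty$, then some step leads from $s$ to a bounded state
$s'$ with $\ell(s')=\ell(s)-1$. So the finite values of $\ell$ form an
initial segment of the nonnegative integers. For $N$ in this segment put
$$\delta_N=\max\{\delta(p):\ \ell(p)=N\},$$
where $p$ runs through the points of all bounded states. By
Lemma~\ref{lem:delta} the sequence $\delta_N$ is non-increasing. It takes
at most $2D+1$ values, so it suffices to bound how long it can stay
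constant.

Suppose that $\delta_N=\delta$ for all $N$ with $N_0<N\leq N_1$. For each
such $N$ choose a point $p_N$ with $\ell(p_N)=N$ and $\delta(p_N)=\delta$,
and let $d$ be its type. Then $p_N\in Z_{d,N_0}$. Let $Y$ be an irreducible
component of $Z_{d,N_0}$ containing $p_N$. It is defined over $k$, as $k$
is algebraically closed.

We claim that $p_N$ is a generic point of $Y$ over $k$. Suppose not, and
let $p\in\C^D$ be a generic point of $Y$. Then $\td k(p)>\td k(p_N)$. Every
polynomial over $k$ which vanishes at $p$ also vanishes at $p_N$, and hence
$p$ is admissible. As $p\in Z_{d,N_0}$, it is a point of a state of type
$d$ with $\ell(p)>N_0$, and $\delta(p)>\delta$. If $\ell(p)$ were finite,
we would have $\delta(p)\leq\delta_{\ell(p)}\leq\delta_{N_0+1}=\delta$. So
$\ell(p)=\infty$, and in particular $p\in Z_{d,N}$. But then
$p_N\in Z_{d,N}$, contrary to $\ell(p_N)=N$. This proves the claim.

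Two generic points of $Y$ satisfy the same polynomial equations over $k$.
By Lemma~\ref{lem:poly}(ii) they have the same value of $\ell$. Therefore
different values of $N$ give different pairs $(d,Y)$. Counting these pairs
with the B\'ezout inequality, we obtain
$$N_1-N_0\leq(nH+1)^n\,\bigl(mn(N_0+1)\bigr)^{O(D)}.$$
Thus $mn(N_1+1)\leq(mn(N_0+1))^{\kappa D}$ with an absolute constant
$\kappa$. Start with $N_0=0$ and apply this inequality to the successive
intervals on which $\delta_N$ is constant. There are at most $2D+1$ of
them. Hence every finite value of $\ell$ is at most
$N^*=(mn)^{(\kappa D)^{2D+1}}$.
\end{proof}

\begin{remark}
The existence of some bound follows already from Lemma~\ref{lem:poly} and
Hilbert's basis theorem. That argument does not tell when the search may
stop, and so it gives no algorithm for varying $n$ and $m$. The idea of
counting the components lost in each dimension is taken from~\cite{NY}.
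Lemma~\ref{lem:delta} is what makes it available here, where a step is not
a map of a single space of coefficients.
\end{remark}

Next we show that no polynomial bound is possible. As in Bolibrukh's
counterexample~\cite{Bol90}, long Jordan blocks force exponents to
coincide. We use this to impose a system of linear equations on them.

Let $m=5$ and $r\geq3$. For $1\leq i\leq5$ and $1\leq\lambda\leq6$ define
permutations $\sigma_{i\lambda}$ of $\{1,\ldots,r\}$ as follows.
\begin{itemize}
\item The permutations $\sigma_{22},\sigma_{42},\sigma_{33},\sigma_{43}$
are the cycle $j\mapsto j+1$ modulo $r$.
\item For $\lambda=4,5,6$, the permutations $\sigma_{1\lambda}$,
$\sigma_{2\lambda}$ and $\sigma_{3\lambda}$ are the products of the
transpositions $(j,j+1)$, $(j+1,j+2)$ and $(j,j+2)$, respectively, over all
$j\equiv\lambda\pmod3$ with $1\leq j\leq r-2$.
\item All other $\sigma_{i\lambda}$ are the identity.
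\end{itemize}
Consider the equations
\begin{equation}\label{eq:linear}
\sum_{i=1}^5\eta_{i,\sigma_{i\lambda}(j)}=0\qquad
(1\leq\lambda\leq6,\ 1\leq j\leq r),
\end{equation}
and write $\Delta_{ij}=\eta_{i,j+1}-\eta_{ij}$. Subtracting the equations
with $\lambda=1$ from the others, we see that (\ref{eq:linear}) is
equivalent to
\begin{equation}\label{eq:solved}
\sum_i\eta_{ij}=0,\qquad \Delta_{2j}=\Delta_{3j}=-\Delta_{4j},\qquad
\Delta_{1j}=\Delta_{2,j+1},\qquad \Delta_{2j}=-2\Delta_{2,j+1},
\end{equation}
each for all $j$ for which it makes sense. One solution is
$$\xi_{ij}=\frac{\sqrt2}{6}\,\theta_i(-2)^{r-j},\qquad
(\theta_1,\ldots,\theta_5)=(-1,2,2,-2,-1).$$
For fixed $i$ the numbers $\xi_{ij}$ are distinct modulo $\Z$.

Let $A_i$ be the matrix with $6\times6$ blocks of size $r$ whose $\lambda$th
diagonal block is $\mathrm{diag}(\xi_{i,\sigma_{i\lambda}(j)})_{j=1}^r$.
All entries of the blocks directly above the diagonal are $1$ if $i\leq4$,
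and $-4$ if $i=5$. The remaining blocks are zero. Then $\sum_iA_i=0$, so
these matrices define a Fuchsian system of dimension $6r$, for any five
poles.

\begin{lemma}\label{lem:example}
Every Fuchsian system with the same poles and the same monodromy as this
one has a real exponent of absolute value at least $2^{r-5}$.
\end{lemma}

\begin{proof}
First we check that $A_i$ has a single Jordan block, of size $6$, for each
eigenvalue $\xi_{ij}$. Suppose that the last nonzero block of an eigenvector
has index $\lambda>1$. That block has exactly one nonzero entry. Then the
eigenvector equation fails in the row of block $\lambda-1$ whose diagonal
entry is $\xi_{ij}$. So the eigenvectors lie in the first block, where the
eigenvalues are simple.

By Proposition~\ref{prop:levelt}(ii) there is at $a_i$ a constant basis
$e_{ij\lambda}$, in which $e_{ij1},\ldots,e_{ij6}$ is a Jordan chain for
$\xi_{ij}$. The invariant subspaces of its $\C$-span are spanned by initial
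segments of the chains. Another Fuchsian system with the same monodromy is
given by a logarithmic lattice $L$ of type $0$. By Lemma~\ref{lem:graded}
its completion at $a_i$ is
$$\bigoplus_{j,\lambda}t^{-w_{ij\lambda}}\OO e_{ij\lambda},\qquad
w_{ij1}\geq\ldots\geq w_{ij6}.$$
By the same lemma, the completion of a $\nabla$-stable subspace $W$ is
spanned by the $e_{ij\lambda}$ with $\lambda\leq\rho_{ij}$. Here $\rho_{ij}$
is the multiplicity of $\xi_{ij}$ as an exponent of $W$ in the original
system. The Fuchs relation and Lemma~\ref{lem:C}(iii) give
\begin{equation}\label{eq:sub}
\deg(L\cap W)=\sum_{i,j}\sum_{\lambda\leq\rho_{ij}}(\xi_{ij}+w_{ij\lambda})
\leq0.
\end{equation}

Put $\varepsilon_\lambda=\sum_{i,j}(\xi_{ij}+w_{ij\lambda})$. These six
numbers are non-increasing, and their sum is $\deg L=0$. Taking for $W$ the
first block of coordinates gives $\varepsilon_1\leq0$. Hence all
$\varepsilon_\lambda$ vanish, and
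$\eta_{ij}=\xi_{ij}+w_{ij\lambda}$ is independent of $\lambda$.

Now let $W$ be spanned by the first $\lambda-1$ blocks and the $j$th
coordinate vector of block $\lambda$. This subspace is stable, and
(\ref{eq:sub}) reads $\sum_i\eta_{i,\sigma_{i\lambda}(j)}\leq0$. The sum of
the left-hand sides over $j$ is $\varepsilon_\lambda=0$. So the exponents
$\eta_{ij}$ of $L$ satisfy~(\ref{eq:linear}). Their difference
$\Delta_{2,r-1}$ is congruent to $\xi_{2r}-\xi_{2,r-1}=\sqrt2$ modulo $\Z$,
and hence $|\Delta_{2,r-1}|>2/5$. By~(\ref{eq:solved}) we get
$|\eta_{22}-\eta_{21}|>2^{r-1}/5$. One of these two exponents therefore has
absolute value greater than $2^{r-2}/5>2^{r-5}$.
\end{proof}

\medskip
\noindent
{\em Proof of Theorem~\ref{thm:bound}.}
Take a Fuchsian system with the given monodromy, and let $s_0$ be the state
of Proposition~\ref{prop:path}. The real parts of its exponents lie between
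$-m$ and $1$. By Theorem~\ref{thm:struct} there is a $\gamma$ with
$|\gamma|\leq N^*$ such that $s_0[\gamma]$ has type $0$. A reduced basis of
its lattice gives an equivalent Fuchsian system whose exponents satisfy
$|\re\beta|\leq N^*+m$. Since $D=3mn^4$, this is the upper bound. The lower
bound is Lemma~\ref{lem:example}.
$\Box$

\medskip
We turn to the algorithm. It uses two standard tools. Moser's
method~\cite{Moser} decides whether a system over $\Qb(x)$ has a logarithmic
lattice at a given point, and finds one if it exists; shearing
transformations then move the exponents into the strip $0\leq\re\beta<1$.
Secondly, by elimination theory (see~\cite{Heintz}) one can decide whether
a polynomial over $\Qb$ vanishes identically on an algebraic set defined
over $\Qb$, and otherwise find a $\Qb$-point of the set where it does not.

\noindent\hrulefill

\begin{enumerate}
\item At each point of $S$, at each pole of $A$ and at $\infty$, compute the
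logarithmic lattice with exponents in the strip. Answer ``no'' if one of
them does not exist, or if one at a point outside $S$ has nonzero residue.
Otherwise these lattices give $L^0$ and $M$.

\item Compute a reduced basis of $(x-a_1)^cL^0$, where
$c=\lfloor\deg L^0/n\rfloor$, its type $d$ and its matrix $P$. Answer ``no''
if $d_1>H$. Let $X$ be the set of solutions of the structure equations with
this fixed $P$.

\item For every $\gamma$ with $|\gamma|\leq N^*(n,m)$, compute the
polynomials of Lemma~\ref{lem:poly}(i) for $h=1$. Answer ``no'' if all of
them vanish on $X$.

\item Otherwise find a $\gamma$ and a $\Qb$-point $p\in X$ at which one of
the polynomials for $\gamma$ is nonzero. Let $s$ be the state of $p$.
Compute a reduced basis of the lattice of $s[\gamma]$, and output its matrix
$T$ in the original coordinates.
\end{enumerate}

\noindent\hrulefill

\medskip
\noindent
{\em Proof of Theorem~\ref{thm:alg}.}
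If the system is equivalent to a Fuchsian one with poles in $S$, then it has
a logarithmic lattice at every point, and a lattice with zero residue at
every point outside $S$. By the uniqueness in
Proposition~\ref{prop:levelt}(i), a negative answer in Step~1 is correct. A
negative answer in Step~2 is correct by Proposition~\ref{prop:path}.

At each $a_i$, the exponents of $(x-a_1)^cL^0$ have real parts differing by
less than $1$. Hence every element of $X$ is admissible, and every state
with this lattice has a point in $X$. If a Fuchsian form exists, then by
Proposition~\ref{prop:path} and Theorem~\ref{thm:struct} there are such a
state $s_0$ and a $\gamma$ with $|\gamma|\leq N^*$ for which $s_0[\gamma]$
has type $0$. By Lemma~\ref{lem:poly}(i), one of the polynomials in Step~3
is then nonzero on $X$. So a negative answer in Step~3 is correct too.

In Step~4 the state $s[\gamma]$ has type $0$. Its lattice is determined by
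finitely many terms of the series in Lemma~\ref{lem:flag}, which can be
computed over $\Qb$. Proposition~\ref{prop:reduced} gives a reduced basis,
and by~(\ref{eq:degP}) the system is Fuchsian in this basis, with poles in
$S$.
$\Box$

\end{document}
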